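\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}

\title{The weakest finite Taylor algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\var}[1]{\mathcal{#1}}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\relstr}[1]{\mathbb{#1}}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that a linear strong Maltsev condition holds in all finite idempotent Taylor algebras if and only if it holds in one explicit family of algebras built from nilpotent groups. Correspondingly, every finite template with a Taylor polymorphism is pp-constructible from a combination of Horn-SAT, 2-SAT and cosets of a nilpotent group.
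\end{abstract}

\section{Introduction}

When Feder and Vardi~\cite{FV} posed the dichotomy conjecture for fixed-template constraint satisfaction problems (CSPs), they traced the tractable cases known to them to two sources: local consistency and cosets of groups. The conjecture is now a theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{ZhukJACM}, and its tractable side consists of the templates with a Taylor polymorphism. These look far more varied than the two original sources. We show that, as far as linear identities and gadget reductions can tell, they are not.

An operation $f$ is \emph{Taylor} if, for each coordinate $i$, it satisfies an identity $f(\ldots)=f(\ldots)$ in the variables $x,y$ with $x$ in position $i$ on the left and $y$ in position $i$ on the right. An algebra or a variety is Taylor if it has an idempotent Taylor term, or equivalently, if it satisfies a non-trivial idempotent Maltsev condition~\cite{Taylor}. By a \emph{linear condition} we mean a strong Maltsev condition in which each side of each identity contains at most one operation symbol.

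Which linear conditions hold in all finite idempotent Taylor algebras? The first non-trivial one was found by Siggers~\cite{Siggers}, and the syntactically optimal ones by Kearnes, Markovi\'c and McKenzie~\cite{KMM}. For a single identity $f(\ldots)=f(\ldots)$, the answer comes from the loop lemma of Barto, Kozik and Niven~\cite{BKN}. To our knowledge, no description of all such conditions has been given. In the narrower setting of congruence meet-semidistributive varieties, a class of two-variable conditions was characterized by a test in one finite algebra~\cite{DMUZ}.

The closest earlier result is the recent theorem of Zhuk~\cite{ZhukUniv} that the singleton version of arc consistency, combined with a level of the affine relaxation, solves every finite Taylor CSP. (Independent announcements are listed there, and several weaker affine algorithms are known to fail~\cite{LP}.) He constructs particular terms, called palette terms, by a reduction to supernilpotent Maltsev algebras, and uses ideas on nilpotent groups developed with Barto and Kompatscher. This gives a rich supply of identities valid in finite Taylor algebras. Our aim is to capture all linear conditions valid in them, and we do so with the following algebras.

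\begin{definition}
Let $G$ be a finite group and $T_G=\{0\}\cup(\{-1,1\}\times G)$. Write a nonzero $a\in T_G$ as $(s(a),g(a))$ and put $s(0)=0$. The algebra $\alg T_G$ on $T_G$ has one ternary operation $t$. If $a,b,c$ are all nonzero, then
$$t(a,b,c)=\bigl(\operatorname{maj}(s(a),s(b),s(c)),\ g(a)\,g(b)^{-1}g(c)\bigr).$$
Otherwise $t(a,b,c)$ is the first nonzero argument, and $t(0,0,0)=0$.
\end{definition}

Their relational counterparts combine Horn clauses, 2-SAT and cosets.

\begin{definition}
The structure $\relstr T_{G,n}$ on $T_G$ has the following relations.
\begin{enumerate}
\item[(H)] The relations $x=0$, \ $x\neq0$, \ and $x=0\Rightarrow y=z$.
\item[(S)] The relations $s(x)+s(y)\geq0$ and $s(x)+s(y)\leq0$.
\item[(C)] For $k=(2|G|)^n$ and each coset $H$ of a subgroup of $G^k$, the relation saying that either $x_1=\dots=x_k=0$, or all $x_i$ are nonzero and $(g(x_1),\ldots,g(x_k))\in H$.
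\end{enumerate}
\end{definition}

The main result has two forms. Theorem~\ref{conditions} says that a linear condition holds in all finite idempotent Taylor algebras if and only if it holds in $\alg T_G$ for every finite nilpotent group $G$. There is no restriction on the number of symbols, identities or variables. Theorem~\ref{templates} says that a finite structure has a Taylor polymorphism if and only if it is pp-constructible from some $\relstr T_{G,n}$ with $G$ nilpotent. So this family is complete for the tractable side of the dichotomy under gadget reductions. The proof does not use the dichotomy theorem, whose algorithmic half follows as a corollary.

In the proof, we assign terms of a given Taylor algebra to the polymorphisms of $\relstr T_{G,n}$. At first the term may also depend on a ranking of the variables. With a ranking at hand, the dual Ramsey theorem makes any auxiliary choice compatible with identification of variables. We then remove the dependence on the ranking step by step. The signs handle absorbing subalgebras, and the group handles affine and polynomially complete quotients.

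\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$. Subuniverses are nonempty. For a binary relation $S$, the power $S^k$ is taken with respect to relational composition. A \emph{polynomial} of an algebra is a term operation with some variables replaced by constants. A surjective homomorphism $\alg B\to\alg B'$ maps the polynomials of $\alg B$ onto those of $\alg B'$.

The variables of an operation $f$ are indexed by a finite set $X$. For $\pi\colon X\to X'$, the \emph{minor} $f^\pi$ is given by $f^\pi(a)=f(a\circ\pi)$. A structure $\relstr B$ is \emph{pp-constructible} from $\relstr A$ if it is homomorphically equivalent to a pp-power of $\relstr A$. For finite structures, this happens exactly when there is a minor-preserving map from the polymorphisms of $\relstr A$ to those of $\relstr B$, and it gives a log-space reduction of the CSP of $\relstr B$ to that of $\relstr A$~\cite{BOP}. All relational signatures are finite.

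A subuniverse $C$ of $\alg B$ \emph{$f$-absorbs} $\alg B$, where $f$ is a term, if $f(C,\ldots,C,B,C,\ldots,C)\subseteq C$ for every position of $B$. This property is kept by nonempty intersections, and by images and preimages under surjective homomorphisms. If a binary relation $S$ $f$-absorbs $R$, then $S^k$ $f$-absorbs $R^k$. Absorption with an unspecified term is transitive~\cite{Cyclic}. We call $\alg B$ \emph{absorption free} if no proper subuniverse absorbs it with a \emph{ternary} term.

For a prime $p$, an idempotent algebra is \emph{$p$-affine} if its universe is an elementary abelian $p$-group whose operation $x-y+z$ is a term operation and commutes with all operations. An algebra is \emph{polynomially complete} if every operation on its universe is a polynomial. We use two facts from Zhuk's theory of strong subalgebras~\cite[Sections 3 and 6]{ZhukStrong}; see also~\cite{ZhukJACM}. His binary absorbing and central subuniverses all absorb with a ternary term.

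\begin{theorem}[Zhuk]
\label{zhuk}
Let $\alg Q$ be a finite idempotent absorption free Taylor algebra with at least two elements.
\begin{enumerate}
\item[(a)] $\alg Q$ has a quotient with at least two elements which is polynomially complete or $p$-affine for some $p$.
\item[(b)] If $\alg Q$ is polynomially complete and $\psi_1,\ldots,\psi_k\colon\alg B\to\alg Q$ are surjective homomorphisms with pairwise different kernels, then $(\psi_1,\ldots,\psi_k)\colon B\to Q^k$ is surjective.
\end{enumerate}
\end{theorem}

We also need a theorem on nonnegative matrices~\cite{PV}, which we state for relations.

\begin{theorem}[Protasov, Voynov]
\label{pv}
Let $R_1,\ldots,R_k$ be subdirect binary relations on a finite set $U$ whose union is strongly connected. Then either some composition of them, with repetitions allowed, equals $U\times U$, or $U$ has a partition into at least two parts on which every $R_i$ acts as a permutation.
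\end{theorem}

The next proposition is standard in absorption theory (see~\cite{AbsSurvey,Brady}). We include the short proof.

\begin{proposition}
\label{abs-facts}
Let $\alg B$ be finite and idempotent, and let $S$ absorb $R\leq\alg B\times\alg B$.
\begin{enumerate}
\item[(a)] If $R=B\times B$ and $S$ is subdirect, then some power of $S$ is $B\times B$.
\item[(b)] If $R$ is reflexive and $S$ contains a directed cycle, then $S$ has a loop.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Replace $S$ by a transitive power and let $f$ be the absorbing term. If $a,b$ carry loops, then changing the arguments of $f(a,\ldots,a)$ to $b$ one at a time gives an $S$-walk, so $(a,b)\in S$. Every element has an edge to and an edge from an element with a loop. Hence $S=B\times B$.

(b) We use induction on $|B|$. We may assume that $|B|>1$ and that the vertices of a cycle of length $l$ generate $\alg B$. Then $S$ is subdirect. The relation $R^l$ contains all pairs of generators, so it equals $B\times B$ by idempotence. By (a), all large powers of $S$ equal $B\times B$. Pick $a\in B$ and let $C$ be the last proper subset among the images of $\{a\}$ under $S^0,S^1,\ldots$. Then $C$ is a subuniverse and each of its elements has an $S$-predecessor in $C$. So $S$ has a cycle inside $C$, and the induction hypothesis applies.
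\end{proof}

Let $\Seq(X)$ be the set of nonempty sequences of distinct elements of a finite set $X$. Two sequences are multiplied by concatenating them and keeping only the first occurrence of each element. This makes $\Seq(X)$ the free left regular band on $X$. The sequences that contain all of $X$ are the \emph{rankings}, and they form an ideal $\Rk(X)$. A surjection $\pi\colon X\to X'$ induces surjections $\Seq(X)\to\Seq(X')$ and $\Rk(X)\to\Rk(X')$. All maps induced by $\pi$ will be denoted by $\pi$ again.

The last tool is a form of the dual Ramsey theorem. It is an instance of Hadek's compactness lemma for Ramsey categories~\cite{Hadek}.

\begin{proposition}
\label{ramsey}
Let $E$ be a functor from finite nonempty sets and surjections to finite nonempty sets, and let $n\geq1$. One can choose $\varepsilon_r\in E(X)$, for all $|X|\leq n$ and $r\in\Rk(X)$, so that $\pi(\varepsilon_r)=\varepsilon_{\pi r}$ for every surjection $\pi$.
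\end{proposition}
\begin{proof}
A surjection $[l]\to[k]$ is \emph{rigid} if it maps the ranking $1,\ldots,l$ to $1,\ldots,k$. Take $N$ large and $d\in E([N])$. Colour each rigid $\pi\colon[N]\to[k]$, $k\leq n$, by $\pi(d)$. The number of colours does not depend on $N$. The Graham--Rothschild theorem~\cite{GR}, applied once for each $k$, gives a rigid $\rho\colon[N]\to[n]$ such that $d_k=\pi\rho(d)$ is the same for all rigid $\pi\colon[n]\to[k]$. Then every rigid $[l]\to[k]$ with $l\leq n$ maps $d_l$ to $d_k$. Regard $r\in\Rk(X)$ as a bijection $[k]\to X$ and put $\varepsilon_r=r(d_k)$. This works because $(\pi r)^{-1}\circ\pi\circ r$ is rigid.
\end{proof}

\section{Rules}

Fix $n$ and a finite group $G$ whose exponent is divisible by $n!$. Let $\Gr(Y)$ be the group of functions $G^Y\to G$ given by group words. It is the free group on $Y$ in the variety generated by $G$. The exponent sum of each variable in an element of $\Gr(Y)$ is well defined modulo the exponent of $G$. We call the total of these sums the \emph{degree}.

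Let $f$ be a polymorphism of $\relstr T_{G,n}$. If $f(a)=0$, then the third relation in (H) shows that $f$ does not depend on the variables where $a$ is nonzero. Together with the first two relations, this shows that $f$ has an essential variable, and that $f(a)=0$ if and only if $a$ vanishes on all essential variables.

A \emph{rule} is a polymorphism $e$ with a set of variables $X_e\subseteq[n]$, all of them essential. By the above, $e^\pi$ is a rule whenever $\pi$ maps $X_e$ onto a subset of $[n]$. We then call $\pi$ a \emph{morphism} $e\to e^\pi$. For an equivalence $\theta$ on $X_e$, we fix a morphism $e\to e/\theta$ with kernel $\theta$.

\begin{proposition}
\label{rules}
Every rule $e$ has the following properties.
\begin{enumerate}
\item[(a)] There is a monotone odd function $\tau_e\colon\{-1,0,1\}^{X_e}\to\{-1,0,1\}$, vanishing only at the zero vector, with $s(e(a))=\tau_e(s\circ a)$.
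\item[(b)] For every nonempty $U\subseteq X_e$ there is $w_{e,U}\in\Gr(U)$ of degree $1$ such that $g(e(a))=w_{e,U}(g\circ a|_U)$ whenever $a$ is nonzero exactly on $U$.
\item[(c)] The only morphism $e\to e$ is the identity.
\end{enumerate}
For a morphism $\pi\colon e\to e'$ we have $\tau_{e'}=\tau_e^\pi$ and $w_{e',U'}=\pi(w_{e,\pi^{-1}U'})$.
\end{proposition}
\begin{proof}
(a) By (S), tuples with opposite signs have values with opposite signs. Hence $\tau_e$ is well defined and odd. If $h\leq h'$, then $h'+(-h)\geq0$, so $\tau_e(h')+\tau_e(-h)\geq0$.

(b) List the tuples that are nonzero exactly on $U$ as $a^1,\ldots,a^k$, where $k=(2|G|)^n$ and repetitions are allowed. For $x\in U$ let $g_x=(g(a^1_x),\ldots,g(a^k_x))$. The values at $(g_x)_{x\in U}$ of all words with exponent sum $1$ form a coset in $G^k$. Apply $e$ to the corresponding relation in (C).

(c) Otherwise some morphism $e\to e$ has an orbit $U$ of prime size $p\leq n$. By (b), all variables have the same exponent sum in $w_{e,U}$. So the degree is divisible by $p$, which is impossible because $p$ divides the exponent of $G$.

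The last sentence holds because $e$ determines $\tau_e$ and $w_{e,U}$.
\end{proof}

A \emph{diagram} $D$ assigns a finite nonempty set $D_e$ to every rule and, functorially, a map $D_e\to D_{e'}$ to every morphism $e\to e'$. In a diagram of algebras, these maps are homomorphisms. A family of maps between two diagrams, or a family of elements of a diagram, is \emph{natural} if it commutes with the morphisms. The diagrams $e\mapsto X_e$ and $e\mapsto\Rk(X_e)$ are denoted by $X$ and $\Rk$.

Our first goal is to combine the words $w_{e,U}$ into one word whose variables are rankings.

\begin{proposition}
\label{transfer}
There is a natural family of elements $W_e\in\Gr(\Rk(X_e))$ of degree $1$.
\end{proposition}
\begin{proof}
We define $W_{e,U}\in\Gr(\Rk(U))$ of degree $1$ for all nonempty $U\subseteq X_e$, by induction on $|U|$, so that
\begin{equation}
\label{W-natural}
\pi(W_{e,U})=W_{e',U'}\quad\text{whenever }\pi\colon e\to e'\text{ and }U=\pi^{-1}U'.
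\end{equation}
Then $W_e=W_{e,X_e}$ is as required.

Write $[b]$ for the generator of $\Gr(\Seq(U))$ given by a sequence $b$. For $x\in U$, let $\delta_x$ be the endomorphism $[b]\mapsto[b][bx]^{-1}$ of this group. The subgroup generated by the sequences containing $x$ is preserved by every $\delta_y$ and annihilated by $\delta_x$. Therefore
$$\delta_x\delta_{y_1}\cdots\delta_{y_j}\delta_x=\delta_x\delta_{y_1}\cdots\delta_{y_j}.$$
Put $\delta_r=\delta_{x_1}\cdots\delta_{x_k}$ for a sequence $r=x_1\ldots x_k$. The displayed identity gives $\pi\delta_r=\delta_{\pi r}\pi$.

Let $b$ be a sequence whose set of entries $P$ is a proper subset of $U$. For $r\in\Rk(U\setminus P)$, the element $\delta_r[b]$ has degree $0$ and equals $[b]$ times a word in sequences longer than $b$. So
$$v_{b,r}=(\delta_r[b])^{-1}[b]$$
is a word of degree $1$ in sequences longer than $b$. The same holds for the word $v_b$ obtained from $W_{e,U\setminus P}$ by substituting $v_{b,r}$ for each variable $r$. Define a homomorphism $\rho\colon\Gr(\Seq(U))\to\Gr(\Rk(U))$ by downward recursion on the length: $\rho[b]=[b]$ if $b$ is a ranking, and $\rho[b]=\rho(v_b)$ otherwise. It preserves degrees. Put
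$$W_{e,U}=w_{e,U}\bigl((\rho[x])_{x\in U}\bigr).$$

To prove \eqref{W-natural}, it suffices to show that $\pi\rho[b]=\rho'[\pi b]$ for all $b$, where $\rho'$ belongs to $e'$ and $U'$. This is clear for rankings. For any other $b$, downward induction gives $\pi\rho[b]=\rho'(\pi v_b)$. There are two cases.
\begin{enumerate}
\item[(a)] $\pi P$ and $\pi(U\setminus P)$ are disjoint. Then $\pi v_{b,r}=v_{\pi b,\pi r}$, and \eqref{W-natural} for $U\setminus P$ gives $\pi v_b=v_{\pi b}$.
\item[(b)] They intersect. Then $\delta_{\pi r}[\pi b]=1$, so $\pi v_{b,r}=[\pi b]$ for all $r$. As $W_{e,U\setminus P}$ has degree $1$, we get $\pi v_b=[\pi b]$.
\end{enumerate}
In both cases $\rho'(\pi v_b)=\rho'[\pi b]$.
\end{proof}

Next we turn to the functions $\tau_e$. A \emph{pattern} $u$ from $e_0$ to $e_k$ is a sequence of rules $e_0,\ldots,e_k$ with a morphism, in either direction, between each two consecutive ones. Patterns can be concatenated, and $u^{-1}$ is the reversed pattern. A \emph{thread} of $u$ in a diagram $D$ is a sequence of elements $a_i\in D_{e_i}$ that respects these morphisms. The pairs $(a_0,a_k)$ coming from threads form a relation $D^u$, and $C+u$ denotes the image of $C\subseteq D_{e_0}$ under $D^u$. If all maps of $D$ are surjective, then $D^u$ is subdirect.

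\begin{proposition}
\label{transport}
Let $u$ be a pattern $e=e_0,\ldots,e_k=e'$.
\begin{enumerate}
\item[(a)] If sign vectors $h,h'$ satisfy $h(x)\leq h'(x')$ for all $(x,x')\in X^u$, then $\tau_e(h)\leq\tau_{e'}(h')$.
\item[(b)] If morphisms $\pi$ from $e$ and $\pi'$ from $e'$ satisfy $\pi(x)=\pi'(x')$ for all $(x,x')\in X^u$, then there are morphisms $\pi_i\colon e_i\to e^\pi$ commuting with the morphisms of $u$, with $\pi_0=\pi$ and $\pi_k=\pi'$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $h_i(y)$ be the maximum of $h(x_0)$ over the threads with $x_i=y$. For a forward morphism $\mu$ we have $h_i\leq h_{i+1}\circ\mu$, and for a backward one $h_i\circ\mu=h_{i+1}$. So $\tau_{e_i}(h_i)$ does not decrease. Moreover $h_0=h$ and $h_k\leq h'$.

(b) Put $\pi_i(y)=\pi(x_0)=\pi'(x_k)$ for any thread with $x_i=y$. Two such threads can be spliced at $y$, so this is well defined. The maps $\pi_i$ commute with the morphisms of $u$, hence the minors $e_i^{\pi_i}$ are all equal.
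\end{proof}

\begin{proposition}
\label{mixing}
Let $p,q$ be patterns from $e$ to $e$. There is a concatenation $u$ of copies of the four patterns $p^{\pm1}q^{\pm1}$, beginning with $pq$, such that $X^u$ is an equivalence.
\end{proposition}
\begin{proof}
Let $P,Q$ be the symmetric closures of $X^p,X^q$, and let $\theta$ be the equivalence they generate. Fix $x\in X_e$. Let $U$ be the set reachable from $x$ by the powers of $P\circ Q$, including $x$ itself, and let $V$ be its image under $P$. Then $Q$ maps $V$ into $U$. The vector $h=1_U-1_V$ satisfies
$$h(y)\leq-h(y')\ \text{ for }(y,y')\in P,\qquad -h(y)\leq h(y')\ \text{ for }(y,y')\in Q.$$
By Proposition~\ref{transport}(a), $\tau_e(h)=\tau_e(-h)$. So $h=0$, that is, $U=V$, and $U$ is the whole $\theta$-class of $x$. Thus the union of the relations of our four patterns is strongly connected on each $\theta$-class.

Suppose that the second alternative of Theorem~\ref{pv} holds on some class. Refine $\theta$ to $\eta$ by splitting this class into the given parts. Each of the four patterns permutes the $\eta$-classes. By Proposition~\ref{transport}(b), this permutation is a morphism $e/\eta\to e/\eta$, so it is the identity. This contradicts strong connectivity.

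Hence, for each $\theta$-class, some concatenation gives the full relation on that class. Let $u$ be $pq$ followed by all these concatenations. Then $X^u=\theta$.
\end{proof}

Call a diagram $D$ \emph{connected} if its maps are surjective and, whenever $u$ is a pattern from $e$ to $e$ such that $X^u$ is an equivalence $\theta$, some power of $D^u$ equals the kernel of $D_e\to D_{e/\theta}$. By Proposition~\ref{transport}(b), $D^u$ is always contained in this kernel. The diagram $X$ is connected.

\begin{proposition}
\label{connected}
Let $D$ be connected. Then so are the following diagrams:
\begin{enumerate}
\item[(a)] the diagram of free algebras on the sets $D_e$ in a locally finite variety,
\item[(b)] the image of an idempotent natural map $D\to D$,
\item[(c)] any subdiagram of $f$-absorbing subuniverses with surjective maps, provided that $D$ is a diagram of idempotent algebras.
\end{enumerate}
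\end{proposition}
\begin{proof}
Let $X^u=\theta$. Replacing $u$ by a power, we may assume that $D^u$ is the kernel.

(a) The relation of $u$ in the new diagram contains the subuniverse generated by $D^u$. This subuniverse is reflexive and symmetric, so its transitive closure is the congruence generated by $D^u$. That is the required kernel.

(b) A natural map sends threads to threads.

(c) Let $D'$ be the subdiagram and $B$ a class of the kernel of $D'_e\to D'_{e/\theta}$. The restriction of $(D')^u$ to $B$ is subdirect and $f$-absorbs $B\times B$. Apply Proposition~\ref{abs-facts}(a) to each class.
\end{proof}

From now on we also fix a finite idempotent Taylor algebra $\alg A$, and all algebras are finite members of the variety it generates. For a finite set $Y$, let $\alg L(Y)$ be the free algebra of this variety on $\Rk(Y)$. Put $\alg L_e=\alg L(X_e)$.

\begin{corollary}
\label{L-connected}
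The diagram $L$ is connected.
\end{corollary}
\begin{proof}
The diagram $e\mapsto\Seq(X_e)$ is connected by (a). Its ideal $\Rk$ is connected by (c), and then $L$ is connected by (a).
\end{proof}

\section{Absorbing case}

We first spread a single absorbing subuniverse over a whole diagram. Propagation along patterns comes from the proof of the bounded width theorem~\cite{BW}. Here the functions $\tau_e$ take the place of local consistency; a related use of comparisons between subsets appears in Brady's vague solutions~\cite{Brady}.

\begin{proposition}
\label{spread}
Let $D$ be a connected diagram of algebras and $m$ a ternary term. If some $\alg D_e$ has a proper $m$-absorbing subuniverse, then $D$ has a proper connected subdiagram of $m$-absorbing subuniverses.
\end{proposition}
\begin{proof}
Consider all proper $m$-absorbing subuniverses of the algebras $\alg D_e$, each labelled by its rule. Draw an edge from $C$ to $C+u$ whenever the latter is proper. Let $K$ be a strong component with no outgoing edges. For $C\in K$, every set $C+u$ is in $K$ or is a whole algebra.

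\begin{claim}
\label{intersect}
Any two members of $K$ at the same rule intersect.
\end{claim}

Suppose that $C,C'\in K$ at the same rule are disjoint. Then every $B\in K$ has a disjoint partner in $K$: if $B+u=C$, take $C'+u^{-1}$.

For a pattern $u$, let $I(u)$ be the collection of proper sets $B+u$ with $B\in K$. Call $u$ \emph{live} if $I(u)\neq\emptyset$. Then $u^{-1}$ is live as well, because it maps a partner of $B+u$ to a set disjoint from $B$. As with synchronizing words of automata, choose a live $z$ with $|I(z)|$ minimal, and let $e$ be its last rule. If $uz$ is live, then $I(uz)\subseteq I(z)$, so $I(uz)=I(z)$. Consequently,
\begin{equation}
\label{sync}
\text{if $uz$ and $zv$ are live, then so is $uzv$.}
\end{equation}
By reversal, the same holds with $z^{-1}$ in place of $z$.

Pick $B\in I(z)$. Pick also $C_0\in K$ at a rule $e_0$ with the fewest possible variables, and a partner $C_0'$ of $C_0$. As $K$ is strongly connected, there is a pattern $p$ from $e$ to $e$ that leads $B$ first to $C_0$, then to $C_0'$, and finally to a member of $K$ which stays proper under $z^{-1}$. Thus $zpz^{-1}$ is live. Strong connectivity also gives a live pattern of the form $q=z^{-1}vz$.

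By reversal and \eqref{sync} for $z^{-1}$, the four patterns $zp^{\pm1}q^{\pm1}$ are live. They end with $z$, so $I(zp^{\pm1}q^{\pm1})=I(z)$. Hence each $p^{\pm1}q^{\pm1}$ permutes the finite set $I(z)$. Take $u$ from Proposition~\ref{mixing} and let $\theta=X^u$. After replacing $u$ by a power, $B+u=B$ and $D^u$ is the kernel of $D_e\to D_{e/\theta}$. So $B$ is the preimage of a proper subset $\bar B\subseteq D_{e/\theta}$, and $\bar B\in K$.

Proposition~\ref{transport}(b) gives compatible morphisms from all rules on $u$ to $e/\theta$. Since the maps of $D$ are surjective, each set through which $u$ leads $B$ is the preimage of $\bar B$ under the corresponding morphism. In particular, $C_0$ and $C_0'$ are preimages of $\bar B$ under two morphisms $e_0\to e/\theta$. These are bijective by the choice of $e_0$, so they are equal by Proposition~\ref{rules}(c). Then $C_0=C_0'$, a contradiction that proves Claim~\ref{intersect}.

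\medskip
Consider the families of labelled $m$-absorbing subuniverses that contain $K$ and all the $D_e$, are closed under patterns, and whose members at the same rule pairwise intersect. By Claim~\ref{intersect} there is such a family. Let $\mathcal F$ be a maximal one.

\begin{claim}
If $C_1,C_2\in\mathcal F$ are at the same rule, then $C=C_1\cap C_2\in\mathcal F$.
\end{claim}

Three pairwise intersecting $m$-absorbing subuniverses have a common element, obtained by applying $m$ to elements of the three pairwise intersections. Let $B\in\mathcal F$ be at the end of a pattern $v$. Applying this observation to $C_1$, $C_2$ and $B+v^{-1}$, we see that $C+v$ meets $B$. If $v'$ has the same ends as $v$, then $C+v{v'}^{-1}$ therefore meets $C_1$ and $C_2$, and so it meets $C$. Hence $C+v$ meets $C+v'$. All the sets $C+v$ can thus be added to $\mathcal F$, and maximality proves the claim.

\medskip
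So $\mathcal F$ has a least member $D'_e$ at every rule. For $\pi\colon e\to e'$, both $\pi(D'_e)$ and $\pi^{-1}(D'_{e'})$ belong to $\mathcal F$, which gives $\pi(D'_e)=D'_{e'}$. The subdiagram $D'$ is proper since $K\subseteq\mathcal F$. It is connected by Proposition~\ref{connected}(c).
\end{proof}

\begin{proposition}
\label{absorbing}
Let $D$ be a connected diagram of algebras with a natural surjective homomorphism $\kappa\colon L\to D$. If some $\alg D_e$ is not absorption free, then there is a natural map from $\Rk$ to a proper subdiagram of subalgebras of $D$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{spread} as long as possible. We get ternary terms $m_1,\ldots,m_k$, $k\geq1$, and diagrams $D=D^{(0)}\supsetneq\dots\supsetneq D^{(k)}$ such that $D^{(i)}_e$ $m_i$-absorbs $D^{(i-1)}_e$ and all the $D^{(k)}_e$ are absorption free.

For an algebra $\alg B$, let $P_0(\alg B)\leq\alg B^B$ consist of the unary polynomials. Let $P_i(\alg B)$ be the least $m_i$-absorbing subuniverse of $P_{i-1}(\alg B)$ that contains the identity map. Let $M(\alg B)$ be the monoid generated by $P_k(\alg B)$, and $E(\alg B)$ its least two-sided ideal. A surjective homomorphism $\alg B\to\alg B'$ maps each of these sets onto its counterpart.

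\begin{claim}
\label{collapse}
Every element of $E(\alg D_e)$ maps $C=D^{(k)}_e$ to a single element of $C$.
\end{claim}

The members of $P_i=P_i(\alg D_e)$ preserve $D^{(i)}_e$. Indeed, by induction, the members of $P_{i-1}$ with this property form an $m_i$-absorbing subuniverse of $P_{i-1}$ containing the identity. So $M(\alg D_e)$ preserves $C$. For $a,b\in C$ put
$$S_i=\{(f(a),f(b)):f\in P_i\}\cap(C\times C).$$
The relation $S_0$ is reflexive on $C$, and $S_i$ $m_i$-absorbs $S_{i-1}$. Since $C$ is absorption free, all the $S_i$ are subdirect by induction. Hence $S_k$ has a cycle, and by Proposition~\ref{abs-facts}(b) it has a loop. So any two elements of $C$ are merged by a member of $M(\alg D_e)$, and some composition of such members is constant on $C$. The members that are constant on $C$ form an ideal, which proves the claim.

\medskip
Apply Proposition~\ref{ramsey} to $Y\mapsto E(\alg L(Y))$. For $r\in\Rk(X_e)$, the homomorphism $\kappa_e$ maps $\varepsilon_r$ to an element of $E(\alg D_e)$. Let $\sigma_e(r)$ be its value on $D^{(k)}_e$. These polynomials commute with the morphisms, and the morphisms preserve $D^{(k)}$. So $\sigma\colon\Rk\to D^{(k)}$ is natural.
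\end{proof}

\section{Absorption free case}

For both kinds of quotients in Theorem~\ref{zhuk}(a), we pass to a minimal polynomial retract, as in tame congruence theory~\cite{HM}. If $N$ is a subset of an algebra, an \emph{$N$-polynomial} is the restriction to $N$ of a polynomial that preserves $N$.

\begin{proposition}
\label{local}
Let $\varphi\colon\alg B\to\alg P$ be a surjective homomorphism, and let $P$ be an abelian group under a polynomial of $\alg P$. Then $\alg B$ has a unary polynomial $\varepsilon$ with $\varepsilon^2=\varepsilon$ and $\varphi\varepsilon=\varphi$ whose image $N$ has the following properties.
\begin{enumerate}
\item[(a)] A unary $N$-polynomial that induces a permutation of $P$ is a permutation of $N$.
\item[(b)] There are $0\in N$ and $N$-polynomials $+,-$, inducing addition and subtraction on $P$, with $0+x=x$, \ $x-x=0$ and $(x-y)+y=x$.
\item[(c)] Let $J$ be the set of unary $N$-polynomials that induce a constant map on $P$. For some $k$, every composition of $k$ members of $J$ is constant.
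\end{enumerate}
\end{proposition}
\begin{proof}
Choose such an $\varepsilon$ with $N$ minimal. Composing with $\varepsilon$, we can lift every polynomial of $\alg P$ to an $N$-polynomial.

(a) If $f$ is such a polynomial, then some power of $f\varepsilon$ is idempotent and induces the identity. By minimality its image is $N$.

(b) Lift the addition to an $N$-polynomial $*$ and the zero to $c\in N$. By (a), $*$ is a quasigroup operation. The inverses of $\alpha(x)=x*c$ and $\beta(y)=c*y$ are their powers. Put $x+y=\alpha^{-1}(x)*\beta^{-1}(y)$ and $0=c*c$. Define $x-y$ by applying the permutation $z\mapsto z+y$ to $x$ exactly $|N|!-1$ times.

(c) Let $f\in J$ satisfy $f^2=f$. The map $x\mapsto x-f(x)$ is a permutation by (a), and it is zero on $f(N)$. So $f$ is constant. In the finite semigroup $J$, a product of $|J|+1$ elements has two equal prefixes, so it can be rewritten with an idempotent factor.
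\end{proof}

\begin{proposition}
\label{affine}
Let $\alg Q$ be $p$-affine. There is a finite $p$-group $G_{\alg Q}$, depending only on $\alg A$, $\alg Q$ and $n$, with the following property. If $G_{\alg Q}$ embeds in $G$, then there is a natural map $\sigma\colon\Rk\to L$ such that $\psi\sigma_e$ is constant for every rule $e$ and every homomorphism $\psi\colon\alg L_e\to\alg Q$.
\end{proposition}
\begin{proof}
For an algebra $\alg B$, let $E(\alg B)$ be the set of pairs $(c,T)$, where $c\in B$ and $T$ is a binary polynomial, such that
\begin{enumerate}
\item[(i)] $\psi T(x,y)=\psi x-\psi c+\psi y$ for every homomorphism $\psi\colon\alg B\to\alg Q$,
\item[(ii)] on the least set that contains $c$ and is closed under the maps $T(x,\cdot)$, $x\in B$, these maps are permutations and generate a $p$-group.
\end{enumerate}
A surjective homomorphism $\alg B\to\alg B'$ maps $E(\alg B)$ into $E(\alg B')$.

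\begin{claim}
$E(\alg B)$ is nonempty.
\end{claim}

Let $\varphi$ be the product of all homomorphisms $\alg B\to\alg Q$, and $\alg P$ its image. For any $o\in P$, the polynomial $x-o+y$ makes $P$ an elementary abelian $p$-group. Apply Proposition~\ref{local} and put $c=0$ and $T(x,y)=\varepsilon(x)+y$. Condition (i) holds. For (ii), it suffices to show that every unary $N$-polynomial $\gamma$ inducing a translation of $P$ has order a power of $p$.

Write $a\equiv_i b$ if every composition of $i$ members of $J$ takes the same value at $a$ and $b$. Then $\equiv_0$ is equality and $\equiv_k$ is the full relation on $N$. Each $\equiv_i$ is preserved by all $N$-polynomials, and the members of $J$ map $\equiv_{i+1}$ into $\equiv_i$.

Assume that $\gamma(y)\equiv_{i+1}y$ for all $y$. Fix $a\in N$ and let $b=\gamma(a)-a$, so that $b\equiv_{i+1}0$. The map $y\mapsto\gamma(y)-y$ is in $J$. Hence $\gamma(y)\equiv_i b+y$ whenever $y\equiv_{i+1}a$. It follows that $\gamma^p(a)\equiv_i f(b)$, where
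$$f(z)=z+(z+\dots+(z+a)\cdots)$$
with $p$ occurrences of $z$. As $f\in J$, we get $f(b)\equiv_i f(0)=a$. Thus $\gamma^p(y)\equiv_i y$ for all $y$. Repeating this $k$ times shows that $\gamma^{p^k}$ is the identity, which proves the claim.

\medskip
Proposition~\ref{ramsey}, applied to $Y\mapsto E(\alg L(Y))$, gives pairs $(c_r,T_r)$. Let $G_{\alg Q}$ be the product of $\mathbb Z_p$ and the $p$-groups from (ii) for these pairs, over all rankings $r$ of subsets of $[n]$. Nothing so far depends on $G$.

If $G_{\alg Q}$ embeds in $G$, the word $W_e$ of Proposition~\ref{transfer} can be evaluated in these groups. For $r\in\Rk(X_e)$, substitute the permutation $T_r(x,\cdot)$ for each variable $x\in\Rk(X_e)$ of $W_e$. Let $\sigma_e(r)$ be the image of $c_r$ under the resulting permutation. A morphism $\pi\colon e\to e'$ maps $c_r$ to $c_{\pi r}$, intertwines $T_r(x,\cdot)$ with $T_{\pi r}(\pi x,\cdot)$, and maps $W_e$ to $W_{e'}$. So $\sigma$ is natural.

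Finally, let $\lambda_x$ be the exponent sum of $x$ in $W_e$. Since $\sum_x\lambda_x\equiv1\pmod p$, condition (i) gives
$$\psi\sigma_e(r)=\psi c_r+\sum_x\lambda_x(\psi x-\psi c_r)=\sum_x\lambda_x\,\psi x,$$
which does not depend on $r$.
\end{proof}

\begin{proposition}
\label{complete}
Let $\alg Q$ be absorption free and polynomially complete, with at least two elements. There is a natural map $\sigma\colon\Rk\to L$ such that $\psi\sigma_e$ is constant for every rule $e$ and every surjective homomorphism $\psi\colon\alg L_e\to\alg Q$.
\end{proposition}
\begin{proof}
For an algebra $\alg B$, let $\Theta(\alg B)$ be the set of congruences with quotient isomorphic to $\alg Q$, and let $\nu$ be their intersection. By Theorem~\ref{zhuk}(b), $\alg P=\alg B/\nu$ is the full product of these quotients.

Every operation on $P$ that acts on each coordinate separately is a polynomial of $\alg P$. To see this, consider the algebra of $l$-ary polynomials of $\alg P$. Each choice of a coordinate and of a tuple in $Q^l$ gives an evaluation homomorphism onto $\alg Q$. Constants and projections show that these homomorphisms have different kernels, so Theorem~\ref{zhuk}(b) applies again.

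Let $E(\alg B)$ be the set of unary polynomials that map each $\nu$-class to a single element of that class.

\begin{claim}
$E(\alg B)$ is nonempty, and every surjective homomorphism $\pi\colon\alg B\to\alg B'$ maps $E(\alg B)$ into $E(\alg B')$.
\end{claim}

Apply Proposition~\ref{local} to the quotient map $\varphi$, with any coordinatewise abelian group structure on $P$. We show that $\varepsilon\in E(\alg B)$. Let $o\in P$ and $Z=N\cap\varphi^{-1}(o)$. Choose a binary $N$-polynomial $h$ whose induced operation $\bar h$ satisfies $\bar h(x,x)=x$ and $\bar h(x,o)=\bar h(o,x)=o$. Compose $h$ along the complete binary tree of depth $k$ to get $h_k$. If all arguments of $h_k$ but one are fixed in $Z$, the resulting map is a composition of $k$ members of $J$. So $h_k$ is constant on tuples from $Z$. But $x\mapsto h_k(x,\ldots,x)$ induces the identity, so it is injective. Hence $|Z|=1$.

Now let $\varepsilon\in E(\alg B)$ be arbitrary. The members of $\Theta(\alg B')$ correspond to the members of $\Theta(\alg B)$ that contain $\ker\pi$. So we only need to show that $\pi\varepsilon$, viewed as a map on $P$, does not depend on any other coordinate $\alpha$. Choose $(c,d)\in\ker\pi\setminus\alpha$. If $\varphi a$ and $\varphi b$ differ only at $\alpha$, there is a polynomial $f$ with $\varphi f(c)=\varphi a$ and $\varphi f(d)=\varphi b$. Then
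$$\pi\varepsilon(a)=\pi\varepsilon f(c)=\pi\varepsilon f(d)=\pi\varepsilon(b),$$
and the claim is proved.

\begin{claim}
There are $\nu$-classes $Z_e\subseteq L_e$ with $\pi(Z_e)\subseteq Z_{e'}$ for every morphism $\pi\colon e\to e'$.
\end{claim}

Say that $\alpha\in\Theta(\alg L_e)$ \emph{descends} to an equivalence $\theta$ on $X_e$ if $\alpha$ contains the kernel of $L_e\to L_{e/\theta}$. Suppose that $\alpha$ descends to $\theta$ and to $\eta$. Repeating the pattern $e\to e/\theta\leftarrow e\to e/\eta\leftarrow e$ gives a pattern $u$ with $X^u=\theta\vee\eta$ and $L^u\subseteq\alpha$. By Corollary~\ref{L-connected}, $\alpha$ descends to $\theta\vee\eta$.

So there is a largest such $\theta$. Call the rule $e/\theta$, together with the image of $\alpha$, the \emph{root} of $(e,\alpha)$. In one representative of each isomorphism type of roots, choose a class of its congruence. Isomorphisms between rules are unique by Proposition~\ref{rules}(c). Taking preimages therefore selects a well-defined $\alpha$-class for every pair $(e,\alpha)$.

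If $\alpha$ is the preimage of $\alpha'$ under $\pi\colon e\to e'$, then $(e,\alpha)$ and $(e',\alpha')$ have isomorphic roots, and the selected $\alpha$-class is the preimage of the selected $\alpha'$-class. Let $Z_e$ be the intersection of all classes selected at $e$. It is nonempty by Theorem~\ref{zhuk}(b), and the claim follows.

\medskip
Apply Proposition~\ref{ramsey} to $Y\mapsto E(\alg L(Y))$, and let $\sigma_e(r)$ be the value of $\varepsilon_r$ on $Z_e$. This map is natural. Its values lie in $Z_e$, on which every surjective $\psi$ is constant.
\end{proof}

\section{General case}

We now put the cases together.

\begin{proposition}
\label{main}
For every finite idempotent Taylor algebra $\alg A$ and every $n$, there are a finite nilpotent group $G$ and a minor-preserving map $\xi$ from the at most $n$-ary polymorphisms of $\relstr T_{G,n}$ to the term operations of $\alg A$.
\end{proposition}
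\begin{proof}
Let $G$ be the product of $\mathbb Z_{n!}$ and the groups $G_{\alg Q}$, where $\alg Q$ runs through the finitely many quotients of $\alg L([n])$ that have at least two elements and are $p$-affine for some $p$. Note that every $\alg L_e$ is a quotient of $\alg L([n])$.

Choose an idempotent natural endomorphism $\kappa$ of $L$ whose image $D$ has the least total size. The diagram $D$ is connected by Corollary~\ref{L-connected} and Proposition~\ref{connected}(b). Any natural map $\Rk\to D$ extends to a natural endomorphism of $L$, and some power of that endomorphism is idempotent. By minimality, the values of any natural map $\Rk\to D$ generate every $\alg D_e$.

By Proposition~\ref{absorbing}, all the $\alg D_e$ are therefore absorption free. Suppose that some $\alg D_e$ has at least two elements, and take a quotient map $\varphi\colon\alg D_e\to\alg Q$ from Theorem~\ref{zhuk}(a). The algebra $\alg Q$ is absorption free too. Proposition~\ref{affine} or~\ref{complete} gives a natural $\sigma\colon\Rk\to L$ such that $\varphi\kappa_e\sigma_e$ is constant. The values of $\kappa_e\sigma_e$ then lie in one class of $\ker\varphi$, which is a proper subuniverse. This is a contradiction.

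So $D$ is a natural family of elements of the algebras $\alg L_e$. Replacing each ranking by its first entry, we obtain a natural family of term operations $d_e$ with variables $X_e$. Given a polymorphism $f$ with variables in $[n]$, let $e$ be the rule on its essential variables, and let $\xi(f)$ be $d_e$ with the other variables added as dummies. The essential variables of $f^\pi$ are the images of those of $f$, so $\xi$ preserves minors.
\end{proof}

\begin{proposition}
\label{T-taylor}
$\alg T_G$ is an idempotent Taylor algebra, and its operation is a polymorphism of $\relstr T_{G,n}$.
\end{proposition}
\begin{proof}
The value $t(a,b,c)$ is zero only if $a=b=c=0$, so $t$ preserves (H). Its sign is the sign of $4s(a)+3s(b)+2s(c)$, so $t$ preserves (S). On three tuples from a relation in (C), it either returns one of them or acts on the coset as $xy^{-1}z$.

A finite idempotent algebra is Taylor unless some subalgebra maps onto a two-element algebra of projections~\cite{BJ}. The nonzero elements form a product of a majority algebra and a Maltsev algebra, which is Taylor. So such a map would be constant on the nonzero elements and would separate them from $0$. This contradicts $t(a,0,0)=t(0,a,0)=t(0,0,a)=a$.
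\end{proof}

\begin{theorem}
\label{conditions}
For a linear condition $C$, the following are equivalent.
\begin{enumerate}
\item[(i)] Every locally finite Taylor variety satisfies $C$ with idempotent terms.
\item[(ii)] Every finite idempotent Taylor algebra satisfies $C$.
\item[(iii)] $\alg T_G$ satisfies $C$ for every finite nilpotent group $G$.
\end{enumerate}
In particular, an idempotent linear condition characterizes Taylor varieties among locally finite ones if and only if it is non-trivial and satisfies (iii).
\end{theorem}
\begin{proof}
Let $n$ bound the arities in $C$ and the number of variables in each identity.

(i)$\Rightarrow$(iii) This follows from Proposition~\ref{T-taylor}.

(iii)$\Rightarrow$(ii) Given $\alg A$, take $G$ and $\xi$ from Proposition~\ref{main}. The map $\xi$ preserves minors, and by idempotence also projections. So it maps term operations of $\alg T_G$ satisfying $C$ to term operations of $\alg A$ satisfying $C$.

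(ii)$\Rightarrow$(i) Apply (ii) to the idempotent reduct of the free algebra on $n$ generators.
\end{proof}

One special case is a loop lemma of arbitrary arity. Let $R$ be a $k$-ary relation on a finite set. Say that $R$ \emph{forces a loop} in $\alg B$ if every subuniverse of $\alg B^k$ containing a homomorphic image of $R$ contains a constant tuple. For a finite algebra, forcing a loop in all its finite powers is equivalent to a linear condition that depends only on $R$; see \cite[Proposition~1]{Olsak} for $k=2$ and~\cite{GJP} in general.

\begin{corollary}
$R$ forces a loop in every finite idempotent Taylor algebra if and only if it forces a loop in all finite powers of the algebras $\alg T_G$ with $G$ nilpotent.
\end{corollary}

\begin{theorem}
\label{templates}
A finite structure $\relstr B$ has a Taylor polymorphism if and only if it is pp-constructible from $\relstr T_{G,n}$ for some finite nilpotent group $G$ and some $n$.
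\end{theorem}
\begin{proof}
Minor-preserving maps preserve Taylor identities, so one direction follows from Proposition~\ref{T-taylor}.

For the other, we may replace $\relstr B$ by its core with constants~\cite{BOP}. Its polymorphisms then form an idempotent Taylor algebra $\alg A$. Let $n$ bound $|B|$ and the number of tuples in each relation, and take $G$ and $\xi$ from Proposition~\ref{main}. For a polymorphism $f$ of $\relstr T_{G,n}$ with any finite set $Y$ of variables, and for $a\colon Y\to B$, put
$$\hat\xi(f)(a)=\xi(f^a)(\mathrm{id}_B).$$
The map $\hat\xi$ preserves minors. Let $R$ be a relation of $\relstr B$ with coordinate projections $p_i\colon R\to B$, and let $r\colon Y\to R$. Then $\hat\xi(f)(p_i\circ r)=\xi(f^r)(p_i)$ for each $i$. These values form a tuple in $R$, since $\xi(f^r)$ is a polymorphism. So $\hat\xi(f)$ is a polymorphism of $\relstr B$.
\end{proof}

Theorem~\ref{templates} yields another proof of the algorithmic half of the dichotomy theorem~\cite{Bulatov,ZhukJACM}.

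\begin{corollary}
The CSP of a finite structure with a Taylor polymorphism is solvable in polynomial time.
\end{corollary}
\begin{proof}
It is enough to solve the CSP of $\relstr T_{G,n}$. We maintain a set $Z$ of variables that are zero in every solution, starting with those constrained by $x=0$. Repeat the following steps until nothing changes.
\begin{enumerate}
\item For a constraint $x=0\Rightarrow y=z$ with $x\in Z$, identify $y$ and $z$.
\item Split the constraints of type (C) into connected components. Add all variables of a component to $Z$ if it meets $Z$ or if its coset constraints have no solution in $G$. The latter can be tested in polynomial time~\cite{FV}.
\item View the constraints of type (S) as a 2-SAT instance on the signs of the variables outside $Z$. Each edge of its implication graph is an inequality between signs that holds in every solution. If $x$ and its negation lie in one strong component, add $x$ to $Z$.
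\end{enumerate}
At the end, the 2-SAT instance and the coset constraints outside $Z$ are solvable. Their solutions combine to an assignment that vanishes exactly on $Z$ and satisfies all constraints, except possibly those of the form $x\neq0$. Accept if and only if no such $x$ lies in $Z$.
\end{proof}

\section{Decidability}

No single group suffices in Theorem~\ref{conditions}. The algebra $\alg T_G$ has a cyclic term of every prime arity $p>|T_G|$~\cite{Cyclic}, while $(\mathbb Z_p,x-y+z)$ has no cyclic term of arity $p$.

The group in Proposition~\ref{main} depends on $\alg A$, and we have no bound for it in terms of the condition alone. So we do not prove that the property in Theorem~\ref{conditions} is decidable. For a given condition there are only finitely many choices of essential variables and of the functions $\tau_e$. What remains is to decide whether the equations between the words $w_{e,U}$ are solvable for all finite nilpotent groups, and we leave this open.

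\end{document}
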